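\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conj}{Schoen's Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\hM}{\widehat M}
\newcommand{\cA}{\mathscr{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Isoperimetric uniformization]{Isoperimetric uniformization and volume comparison in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
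We prove that every metric on a closed hyperbolic manifold of dimension three or four is conformal to a possibly degenerate metric which has the hyperbolic volume and whose universal cover satisfies the sharp isoperimetric inequality of hyperbolic space at all volumes. For surfaces, this statement is a form of the uniformization theorem. Applied to small domains, it proves Schoen's volume conjecture in dimension four. Applied to large domains, it gives an $L^1$ strengthening of the inequality of Besson, Courtois and Gallot. The proof combines a sharp estimate for a Monge--Amp\`ere equation on hyperbolic space with a fixed point argument for barycenter maps.
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic metrics are expected to minimize volume under very weak assumptions on curvature. The central problem of this kind goes back to \cite{Schoen}:

\begin{conj}
If $(M^n,\bar g)$ is a closed hyperbolic manifold, then every metric $g$ on $M$ with $R_g\ge -n(n-1)$ satisfies $V_M(g)\ge V_M(\bar g)$.
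\end{conj}

In dimension three, the conjecture follows from the work of Perelman \cite{Perelman}; see \cite{AST}. Besson, Courtois and Gallot proved it near $\bar g$ \cite{BCG1}, and Yuan obtained the corresponding local comparison for all strictly stable Einstein metrics with non-zero Einstein constant \cite{Yuan}. A global bound with a non-sharp constant follows from \cite{OpenAI}. Bray's conjecture, which is the other problem considered in \cite{Yuan}, was recently settled in \cite{JLW}. Schoen's conjecture is listed as open for $n\ge4$ in \cite{McCormick}.

A second comparison concerns large scales. By \cite{BCG2}, a metric with $V_M(g)\le V_M(\bar g)$ has volume entropy at least $n-1$.

Both statements are related to isoperimetry. Scalar curvature is the first correction to the isoperimetric ratio of a small ball, and entropy is bounded below by the linear isoperimetric constant of the universal cover. One may therefore ask for a comparison with the entire isoperimetric profile $I$ of $\Hn$. Here $I(v)$ is the boundary area of a geodesic ball of volume $v$.

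No such comparison holds for $g$ itself, since a small bubble attached through a thin neck violates it. However, a conformal change can remove the bubble. On a surface, the uniformization theorem shows that a conformal change removes every obstruction. We prove that this remains true in dimensions three and four.

Let $(N^n,\bar g)$ be a closed hyperbolic manifold and let $M^n$ be a closed connected manifold. We call a continuous map $F:M\to N$ \emph{dominant} if every map homotopic to $F$ is onto. Maps of non-zero degree are dominant, and so is the identity of $N$. Let $\hM\to M$ be the pull-back of the covering $\Hn\to N$. When $F$ is the identity, $\hM$ is the universal cover.

\begin{defn}
An \emph{isoperimetric factor} for a metric $g$ on $M$ is a bounded upper semicontinuous function $z:M\to[0,\infty)$ such that
\begin{equation}\label{eq:iso}
\int_{\partial\Omega}z^{n-1}\,d\sigma_g\ \ge\ I\Big(\int_\Omega z^n\,dv_g\Big)
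\end{equation}
for every relatively compact open set $\Omega\subset\hM$ with smooth boundary.
\end{defn}

In other words, the conformal metric $z^2g$ satisfies the isoperimetric inequality of $\Hn$ on $\hM$. Our main result is the following:

\begin{thmA}
Let $n\in\{3,4\}$ and let $F:M^n\to(N^n,\bar g)$ be a dominant map to a closed hyperbolic manifold. Then every Riemannian metric $g$ on $M$ has an isoperimetric factor $z$ with
$$\int_M z^n\,dv_g=V_N(\bar g).$$
\end{thmA}

\begin{remark}
There is no assumption on the curvature of $g$ or on its distance from $\bar g$. The volume is the best possible: for $(M,g)=(N,\bar g)$, no isoperimetric factor has larger volume, and only $z=1$ attains it, up to null sets. See Proposition \ref{prop:upper}. We do not claim that $z$ is smooth or positive.
\end{remark}

Small balls in \eqref{eq:iso} give the volume comparison with respect to scalar curvature:

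\begin{corA}
In the setting of Theorem A, if $R_g\ge-n(n-1)$, then
$$V_M(g)\ge V_N(\bar g),$$
and equality implies that $g$ is hyperbolic. In particular, Schoen's conjecture holds in dimension four.
\end{corA}

\begin{remark}
By \cite[Appendix A]{Yuan}, it follows that the hyperbolic metric attains the Yamabe invariant of a closed hyperbolic four-manifold. In dimension three, our proof does not use Ricci flow.
\end{remark}

Domains of any other size give a sharp comparison in which $z$ no longer appears. Write $\Gamma=\pi_1(N)$.

\begin{corB}
In the setting of Theorem A, suppose that $V_M(g)\le V_N(\bar g)$. Let $f_1,\dots,f_k\in C_c^\infty(\hM)$ be non-negative functions whose $\Gamma$-translates form a partition of unity. If each set $\{f_j>0\}$ has volume at most $v$, then
$$\max_{\hM}\ \sum_{j=1}^k\sum_{\gamma\in\Gamma}|\nabla(f_j\circ\gamma)|\ \ge\ \frac{I(v)}{v}\ >\ n-1.$$
\end{corB}

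\begin{remark}
The constant is sharp for every $v$. For $g=\bar g$, it is approached by smoothing the normalized characteristic functions of all balls of volume $v$ and discretizing their centers. The method of \cite{BCG2} bounds the maximum of $\sum|\nabla f|^2/f$ below by $(n-1)^2$. That bound follows from Corollary B and the Cauchy--Schwarz inequality.
\end{remark}

Theorem A rests on the existence of convex functions with small gradient and large Hessian determinant:

\begin{thmB}
Let $n\in\{3,4\}$ and let $q:\Hn\to[0,1]$ be measurable with compact support. There is a convex $1$-Lipschitz function $\varphi$ on $\Hn$ such that
$$n\int_{\Hn}q^{\frac{n-1}{n}}(\det\nabla^2\varphi)^{\frac1n}\,dv\ \ge\ I\Big(\int_{\Hn}q\,dv\Big).$$
\end{thmB}

The Euclidean counterpart of $\varphi$ is a Brenier potential. The use of such maps in isoperimetric problems goes back to Gromov \cite{Gromov} and Trudinger \cite{Trudinger}. Serre \cite{Serre} showed that they also control positive symmetric tensors of arbitrary anisotropy. In $\Hn$, the cofactor field of a convex function is used in \cite{ABP} to obtain the \emph{Euclidean} constant. We add a second term to this field, which recovers the whole hyperbolic profile.

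To pass from Theorem B to Theorem A, we adapt the barycenter map of \cite{BCG2}. The Busemann functions are replaced by convex functions which depend on the map itself, so the map is found by a fixed point theorem.

\begin{remark}
We have not been able to prove Theorem A for $n\ge5$. Its reduction to Theorem B and the proofs of both corollaries work in all dimensions $n\ge 3$. The restriction comes from one term in formula \eqref{eq:divY}.
\end{remark}

Section 2 fixes the notation, and Section 3 contains the divergence formulas. We prove Theorem B in Section 4, Theorem A in Section 5 and the corollaries in Section 6. Appendix A supplies the facts about non-smooth convex functions.

\section{Notations and conventions}

\begin{enumerate}
\item Hyperbolic metrics have curvature $-1$. We fix a point $o\in\Hn$ and write $B_L$ for the ball of radius $L$ about $o$. We set $p=\frac n{n-1}$, and $\omega_n$ is the volume of the Euclidean unit ball.

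\item The area and volume of a hyperbolic ball of radius $r$ are
$$\mathsf A(r)=n\omega_n\sinh^{n-1}r,\qquad \mathsf V(r)=\int_0^r\mathsf A(s)\,ds.$$
Thus $I(\mathsf V(r))=\mathsf A(r)$ and $I'(\mathsf V(r))=(n-1)\coth r$. It follows that $I$ is increasing and concave, $I(v)>(n-1)v$ for $v>0$, and $I(v)\ge n\omega_n^{1/n}v^{1/p}$. As $v\to0$,
\begin{equation}\label{eq:Iexp}
I(v)=n\omega_n^{\frac1n}v^{\frac1p}\Big[1+\frac{n-1}{2(n+2)}\Big(\frac v{\omega_n}\Big)^{\frac2n}(1+o(1))\Big].
\end{equation}

\item For a symmetric endomorphism $H$, we write $\sigma_k$ for the $k$-th elementary symmetric function of its eigenvalues. The Newton tensors are $P_{-1}=0$ and $P_k=\sigma_k\,\mathrm{Id}-HP_{k-1}$. They satisfy (see \cite{Reilly})
$$P_n=0,\qquad \tr P_k=(n-k)\sigma_k,\qquad \tr(P_kH)=(k+1)\sigma_{k+1},\qquad d\sigma_k=\tr(P_{k-1}dH).$$

\item The Hessian of a convex function is taken almost everywhere, in the sense of Alexandrov; see Appendix A. We put
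$$\cA(q,\varphi)=n\int_{\Hn}q^{\frac1p}(\det\nabla^2\varphi)^{\frac1n}\,dv.$$
This is concave in $\varphi$, by Minkowski's determinant inequality. It is upper semicontinuous in $(q,\varphi)$, by Lemma \ref{lem:usc}.

\item The heat semigroup of $\Hn$ or of $(M,g)$ is denoted by $S_t$. Functions and measures on $M$ are identified with their $\Gamma$-invariant lifts to $\hM$. Integrals are taken with respect to Riemannian volume unless another measure is shown.
\end{enumerate}

\section{Divergence formulas}

In this section, $\varphi$ is a smooth function on a domain in $\Hn$, and
$$X=\nabla\varphi,\qquad t=|X|,\qquad H=\nabla^2\varphi.$$

\begin{lemma}\label{lem:div}
Let $a=a(t)$ be smooth and let $0\le k\le n-1$. Where $t>0$,
$$\dv(aP_kX)=\big((k+1)a+ta'\big)\sigma_{k+1}+(n-k)\,a\,P_{k-1}(X,X)-\frac{a'}t\,P_{k+1}(X,X).$$
\end{lemma}

\begin{proof}
The Ricci identity in curvature $-1$ reads $\nabla_iH_{jl}-\nabla_jH_{il}=X_i\delta_{jl}-X_j\delta_{il}$. Differentiating the definition of $P_k$ therefore gives
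$$\dv P_k=(\tr P_{k-1})X-P_{k-1}X-H\dv P_{k-1}.$$
By induction, $\dv P_k=(n-k)P_{k-1}X$. The lemma now follows from $\nabla t=HX/t$ and $P_kH=\sigma_{k+1}\mathrm{Id}-P_{k+1}$.
\end{proof}

Given $\tau>0$, define $\rho$, $c$ and $\kappa$ by
$$\tau=\sinh\rho,\qquad c=\cosh\rho,\qquad \kappa=\kappa(t)=\sqrt{1+\min\{t,\tau\}^2}\in[1,c].$$
We use the following non-negative functions of $t$ and the constant $e=e(\tau)$:
$$
\begin{array}{c|cccc}
 & a_0 & a_2 & a_4 & e\\[2pt] \hline
\rule{0pt}{22pt} n=3 & \dfrac{c}{\kappa^3} & \dfrac{c-\kappa}{\kappa} & 0 & 4\pi(c\rho-\tau)\\[12pt]
n=4 & \dfrac{3c^2-\kappa^2}{2\kappa^5} & \dfrac{c^2-\kappa^2}{2\kappa^3} & \dfrac{3(c-\kappa)^2}{2\kappa} & 2\pi^2(c-1)^2
\end{array}
$$
In both dimensions, direct calculation gives
\begin{equation}\label{eq:model}
a_0\kappa^n-\binom n2a_2\kappa^{n-2}+a_4=n\kappa-(n-1)c,\qquad e=\tau\mathsf A(\rho)-(n-1)c\,\mathsf V(\rho).
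\end{equation}

The next identity is of Gauss--Bonnet type.

\begin{proposition}\label{prop:GB}
Let $n\in\{3,4\}$. Suppose that $\varphi\in C^\infty(\overline{B_L})$ satisfies $H>0$, and that $\varphi=0$ and $t\ge\tau$ on $\partial B_L$. Then
$$\int_{\{t<\tau\}}\big(a_0\sigma_n-a_2\sigma_{n-2}+a_4\big)\,dv=e(\tau).$$
\end{proposition}

\begin{proof}
For $0<t\le\tau$, put
$$\beta=\int_t^\tau a_2(s)s^{n-3}\,ds,\qquad \chi=(n-2)\beta+t^{n-2}a_2,\qquad a=-\frac{\chi}{t^n},\qquad b=\frac{\beta}{t^{n-2}}.$$
Then
$$b'=ta,\qquad (n-2)b+tb'=-a_2,\qquad na+ta'=-\frac{a_2'}{t}=a_0.$$
By Lemma \ref{lem:div}, the vector field $Y=aP_{n-1}X+bP_{n-3}X$ satisfies
\begin{equation}\label{eq:divY}
\dv Y=a_0\sigma_n-a_2\sigma_{n-2}+3b\,P_{n-4}(X,X).
\end{equation}
For $n=3$, the last term vanishes. For $n=4$, it equals $3\beta$, and $\beta=(c-\kappa)^2/(2\kappa)$. So it equals $a_4$ in both cases. (For $n\ge5$, it would be a positive term depending on $H$.)

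Since $a(\tau)=b(\tau)=0$, we may extend $Y$ by zero to $\{t\ge\tau\}$. The extension vanishes on $\partial B_L$ and is locally Lipschitz away from the unique critical point $x_0$ of $\varphi$. In normal coordinates at $x_0$, with $H_0=H(x_0)$,
$$Y(x)=-\chi(0)\,\frac{(\det H_0)\,x}{|H_0x|^n}+O(|x|^{2-n}).$$
The outward flux of $Y$ through a small sphere about $x_0$ thus tends to $-n\omega_n\chi(0)$. Finally, $n\omega_n\chi(0)=n(n-2)\omega_n\beta(0)=e$, and the divergence theorem completes the proof.
\end{proof}

By Maclaurin's inequality, the integrand above is at most $Q(t,\det H)$, where
$$Q(t,D)=a_0D-\binom n2a_2D^{\frac{n-2}n}+a_4.$$
For $t\ge\tau$, we have $Q=a_0D\ge0$. So under the assumptions of Proposition \ref{prop:GB},
\begin{equation}\label{eq:GB}
e(\tau)\le\int_{B_L}Q(t,\det H)\,dv.
\end{equation}

We now choose the right-hand side of our Monge--Amp\`ere equation. For $q\in[0,1]$, let
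$$G_\tau(q,t)=\kappa^n\big(q+(1-q)\ell^2\big),\qquad \ell=\begin{cases}0,&n=3,\\ \frac{c-\kappa}{c+\kappa},&n=4.\end{cases}$$
This function is continuous in $(\tau,q,t)$, and $q\kappa^n\le G_\tau\le c^n$.

\begin{lemma}\label{lem:Q}
For $q\in[0,1]$ and $t\ge0$, we have $Q(t,G_\tau(q,t))\le q\,\big(n\kappa-(n-1)c\big)$.
\end{lemma}

\begin{proof}
Since $Q$ is convex in $D$ and $G_\tau$ is affine in $q$, it suffices to consider $q=1$ and $q=0$. For $q=1$, equality holds by \eqref{eq:model}. For $q=0$ and $n=3$, both sides vanish. For $q=0$ and $n=4$,
$$2\kappa\,Q(t,\kappa^4\ell^2)=(c-\kappa)^2\Big(\frac{3c^2-\kappa^2}{(c+\kappa)^2}-3\Big)\le0.\qedhere$$
\end{proof}

\section{Convex functions on hyperbolic space}

We need the classical solvability of the Dirichlet problem:

\begin{theorem}[Guan \cite{Guan1,Guan2}]\label{thm:Guan}
Let $\Omega$ be a compact Riemannian manifold with smooth non-empty boundary, and let $D\in C^\infty(\Omega)$ be positive. Suppose that some $\underline\varphi\in C^\infty(\Omega)$ vanishes on $\partial\Omega$ and satisfies $\nabla^2\underline\varphi>0$ and $\det\nabla^2\underline\varphi\ge D$. Then there is a unique $\varphi\in C^\infty(\Omega)$ which vanishes on $\partial\Omega$ and satisfies $\nabla^2\varphi>0$ and $\det\nabla^2\varphi=D$.
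\end{theorem}

The plan is to solve $\det\nabla^2\varphi=G_\tau(q,|\nabla\varphi|)$ on a large ball, with $\tau$ equal to the average slope $|\varphi(o)|/L$. By convexity, the gradient is then at least $\tau$ on the boundary, and is at most about $\tau$ near the center.

\begin{proposition}\label{prop:ball}
Let $n$ and $q$ be as in Theorem B, with $v=\int q>0$ and $\supp q\subset B_L$. There are $\tau>0$ and a convex Lipschitz function $\varphi$ on $\overline{B_L}$ such that
$$\varphi|_{\partial B_L}=0,\qquad |\varphi(o)|\le\tau L,\qquad \cA(q,\varphi)\ge\tau I(v).$$
\end{proposition}

\begin{proof}
Let $\tau_0=nv/I(v)$. Since $e/c\to\infty$ as $\tau\to\infty$, we can fix $\tau_1>\tau_0$ such that
\begin{equation}\label{eq:tau1}
e(\tau_1)>v\sqrt{1+\tau_1^2}.
\end{equation}
Define $K$ by $K^n=1+(1+\tau_1^2)^{n/2}$. Let $\mathcal C$ be the set of convex functions on $\overline{B_L}$ which vanish on the boundary and have Lipschitz constant at most $K\sinh L$. It is a compact convex subset of $C^0(\overline{B_L})$.

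Fix $\eta\in(0,1)$. For $\psi\in\mathcal C$, let $\tau(\psi)$ be the point of $[\tau_0,\tau_1]$ nearest to $|\psi(o)|/L$. Consider the problem
\begin{equation}\label{eq:MA}
\det\nabla^2\varphi=\eta+S_\eta\big[\mathbf 1_{B_L}G_{\tau(\psi)}(q,|\nabla\psi|)\big]\ \text{ in }B_L,\qquad\varphi=0\ \text{ on }\partial B_L.
\end{equation}
Its right-hand side is smooth and takes values in $[\eta,K^n]$. The function $\underline\varphi=K(\cosh d(o,\cdot)-\cosh L)$ is a subsolution, so Theorem \ref{thm:Guan} gives a solution $\varphi$. The comparison principle yields $\underline\varphi\le\varphi\le0$. Hence $|\nabla\varphi|\le K\sinh L$ on the boundary, and by convexity everywhere. Thus $\varphi\in\mathcal C$.

The map $\psi\mapsto\varphi$ is continuous. Indeed, uniform convergence in $\mathcal C$ implies convergence of gradients almost everywhere. The right-hand sides of \eqref{eq:MA} then converge uniformly, and so do the solutions, by comparison with $(1\pm\delta)\varphi$. Schauder's theorem provides a fixed point $\varphi_\eta$. Put $\tau_\eta=\tau(\varphi_\eta)$.

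Along a sequence $\eta\to0$, we have $\varphi_\eta\to\varphi$ in $\mathcal C$ and $\tau_\eta\to\tau$. Write $t=|\nabla\varphi|$. By \eqref{eq:MA}, the uniformly bounded functions $\det\nabla^2\varphi_\eta$ converge to $G_\tau(q,t)$ in $L^1(B_L)$. Lemma \ref{lem:usc} gives
$$\cA(q,\varphi)\ge n\int q^{\frac1p}G_\tau(q,t)^{\frac1n}\ge n\int q\kappa.$$
It remains to show that $|\varphi(o)|\le\tau L$ and $n\int q\kappa\ge\tau I(v)$. After passing to a subsequence, there are two cases.

Suppose first that $|\varphi_\eta(o)|<\tau_0L$ for all $\eta$. Then $\tau=\tau_0$ and $|\varphi(o)|\le\tau L$. Moreover, $n\int q\kappa\ge nv=\tau I(v)$.

Suppose next that $|\varphi_\eta(o)|\ge\tau_0L$ for all $\eta$. Then $|\varphi_\eta(o)|\ge\tau_\eta L$, and convexity along the rays from $o$ gives $|\nabla\varphi_\eta|\ge\tau_\eta$ on $\partial B_L$. We pass to the limit in \eqref{eq:GB} and apply Lemma \ref{lem:Q}:
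\begin{equation}\label{eq:key}
e(\tau)\le\int q\,\big(n\kappa-(n-1)c\big)\le cv.
\end{equation}
By \eqref{eq:tau1}, this forces $\tau<\tau_1$. Therefore $\tau_\eta=|\varphi_\eta(o)|/L$ for small $\eta$, and $|\varphi(o)|=\tau L$. Finally, \eqref{eq:key}, \eqref{eq:model} and the concavity of $I$ give
$$n\int q\kappa\ \ge\ e+(n-1)cv\ =\ \tau\Big[I(\mathsf V(\rho))+I'(\mathsf V(\rho))\big(v-\mathsf V(\rho)\big)\Big]\ \ge\ \tau I(v).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem B]
We may assume that $v=\int q>0$. For large $L$, take $\varphi$ and $\tau$ from Proposition \ref{prop:ball}. Let $x\in B_r$, where $r<L$. Convexity along the geodesic from $x$ through $o$ to $\partial B_L$ gives
$$|\varphi(x)|\le\frac{L+r}L\,|\varphi(o)|\le\tau(L+r).$$
Every geodesic from $x$ travels at least $L-r$ before it reaches $\partial B_L$. So all directional derivatives of $\varphi$ at $x$ are at most $|\varphi(x)|/(L-r)$.

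It follows that $\psi_L=(\varphi-\varphi(o))/\tau$ is $\frac{L+r}{L-r}$-Lipschitz on $B_r$. Also, $\cA(q,\psi_L)\ge I(v)$. As $L\to\infty$, a subsequence converges locally uniformly to a convex $1$-Lipschitz function on $\Hn$. By Lemma \ref{lem:usc}, the limit satisfies the required inequality.
\end{proof}

\section{Isoperimetric uniformization}

Fix $g$ and write $V=V_N(\bar g)$. A \emph{test pair} $(f,h)$ consists of $f\in C_c^\infty(\hM)$ and $h\in C_c(\hM)$ such that
$$f\ge0,\qquad 0\le h\le1,\qquad f\ge1\ \text{ on }\supp h.$$
We first treat finitely many test pairs $(f_j,h_j)$, $1\le j\le k$.

Let $\Sigma$ be the simplex of probability vectors in $\mathbb R^k$. Let $\Phi$ be the set of convex $1$-Lipschitz functions on $\Hn$ which vanish at $o$. It is convex, and it is compact for locally uniform convergence. Fix a non-negative $f_0\in C_c^\infty(\hM)$ with $\sum_\gamma f_0\circ\gamma=1$, and a number $\lambda>0$. For $\mu\in\Sigma$, $\varphi=(\varphi_j)\in\Phi^k$ and $y\in\hM$, define a function on $\Hn$ by
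$$E_y(x)=\sum_{\gamma\in\Gamma}\Big[\frac\lambda2f_0(\gamma y)\,d(\gamma x,o)^2+\sum_{j=1}^k\mu_jf_j(\gamma y)\,\varphi_j(\gamma x)\Big].$$
The sum is locally finite in $y$, and $E_y$ is $\lambda$-strongly convex. Let $u(y)=u_{\mu,\varphi}(y)$ be its unique minimum point.

\begin{lemma}\label{lem:bar}
The map $u:\hM\to\Hn$ is Lipschitz and $\Gamma$-equivariant, and it induces a surjection $M\to N$. It depends continuously on $(\mu,\varphi)$, for locally uniform convergence. Almost everywhere on the set where $J=|\det du|$ is positive,
\begin{equation}\label{eq:jac}
nJ^{\frac1n}\sum_{j,\gamma}\mu_j\Big[f_j\cdot(\det\nabla^2\varphi_j)^{\frac1n}\circ u\Big]\circ\gamma\ \le\ \sum_{j,\gamma}\mu_j|\nabla f_j|\circ\gamma+K_0\lambda.
\end{equation}
The constant $K_0$ is independent of $\lambda$, $\mu$ and $\varphi$.
\end{lemma}

\begin{proof}
Equivariance follows from $E_{\gamma y}(\gamma x)=E_y(x)$. Let $y$ and $y'$ range over a compact set. The quadratic term confines $u(y)$ to a ball which is independent of $(\mu,\varphi)$. On this ball, $E_y-E_{y'}$ has Lipschitz constant $O(d(y,y'))$. Strong convexity gives
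$$\lambda\,d(u(y),u(y'))^2\le(E_y-E_{y'})(u(y'))-(E_y-E_{y'})(u(y)),$$
so $u$ is Lipschitz. The same comparison, applied to two choices of $(\mu,\varphi)$, proves continuous dependence. The geodesic homotopy from $u$ to the lift of $F$ is equivariant. Hence the induced map $M\to N$ is homotopic to $F$, and so it is onto.

Write $E_y=\sum_\alpha c_\alpha(y)\psi_\alpha$. Here the $\psi_\alpha$ are the translates of $\frac12d(\cdot,o)^2$ and of the $\varphi_j$, and the $c_\alpha\ge0$ are their coefficients. By the area formula, the preimage of a null set meets $\{J>0\}$ in a null set. So for almost every $y$ with $J(y)>0$, the point $x=u(y)$ is regular for every $\psi_\alpha$, in the sense of Appendix A.

For $y'$ near $y$, we have $0\in\sum c_\alpha(y')\,\partial\psi_\alpha(u(y'))$. Expanding by \eqref{eq:Alex} in normal coordinates at $x$, we obtain
\begin{equation}\label{eq:implicit}
\Big(\sum_\alpha c_\alpha\nabla^2\psi_\alpha\Big)\circ du=-\sum_\alpha\nabla\psi_\alpha\otimes dc_\alpha.
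\end{equation}

We estimate the trace norm of the right-hand side, that is, the sum of its singular values. The terms involving the $\varphi_j$ contribute at most $\sum\mu_j|\nabla f_j|\circ\gamma$. The other terms add up to
$$\lambda\sum_\gamma\exp_x^{-1}(\gamma^{-1}o)\otimes d(f_0\circ\gamma).$$
Since $\sum d(f_0\circ\gamma)=0$, we may subtract one of the vectors $\exp_x^{-1}(\gamma^{-1}o)$ from all of them. The map $\exp_x^{-1}$ is $1$-Lipschitz, and the points $\gamma^{-1}o$ with $\gamma y\in\supp f_0$ form a set of uniformly bounded diameter. So these terms contribute at most $K_0\lambda$.

The trace norm of a linear map is at least $n|\det|^{1/n}$. Applying Minkowski's determinant inequality to the left-hand side of \eqref{eq:implicit} gives \eqref{eq:jac}.
\end{proof}

\begin{proposition}\label{prop:finite}
For every $\varepsilon>0$, there is a non-negative $\theta\in L^1(M)$ with $\int_M\theta=V$ such that
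$$\int_{\hM}\theta^{\frac1p}|\nabla f_j|\ \ge\ I\Big(\int_{\hM}h_j\theta\Big)-\varepsilon\qquad(1\le j\le k).$$
\end{proposition}

\begin{proof}
For a density $\theta\ge0$ of mass $V$, let
$$D_j(\theta)=I\Big(\int h_j\theta\Big)-\int\theta^{\frac1p}|\nabla f_j|.$$
By H\"older's inequality, $\int_M\theta^{1/p}\le K_1:=V^{1/p}V_M(g)^{1/n}$. Choose $\lambda$ so that $K_0K_1\lambda\le\varepsilon/2$.

Jensen's inequality gives $(S_\delta\theta)^{1/p}\ge S_\delta(\theta^{1/p})$. The semigroup is symmetric, and it converges uniformly on the continuous functions $\sum_\gamma h_j\circ\gamma$ and $\sum_\gamma|\nabla f_j|\circ\gamma$. We can therefore fix $\delta>0$ such that
\begin{equation}\label{eq:moll}
D_j(S_\delta\theta)\le D_j(\theta)+\varepsilon/2
\end{equation}
for all $j$ and all densities $\theta$ of mass $V$.

Let $\mathcal P$ be the set of non-negative measures on $M$ of mass $V$. The function $\theta\mapsto D_j(S_\delta\theta)$ is weak-$*$ continuous on $\mathcal P$. Choose a closed ball $B\subset\Hn$ containing all the sets $u_{\mu,\varphi}(\supp h_j)$. Let $\mathcal Q=\{q\in L^\infty(B):0\le q\le1\}$, with the weak-$*$ topology.

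To each point $(\mu,\varphi,\theta,q)$ of the compact convex set $\Sigma\times\Phi^k\times\mathcal P\times\mathcal Q^k$, we assign all points $(\mu',\varphi',\theta',q')$ of the same set which satisfy the following conditions, where $u=u_{\mu,\varphi}$:
\begin{itemize}
\item[(a)] $\mu'$ maximizes $\sum_j\mu_j'D_j(S_\delta\theta)$ over $\Sigma$;
\item[(b)] $\cA(q_j,\varphi_j')\ge I(\int q_j)$ for all $j$;
\item[(c)] $u_*\theta'=dv$ on $\Hn$, and $u_*(h_j\theta')=q_j'\,dv$ for all $j$.
\end{itemize}

Condition (b) can be met by Theorem B. To meet (c), push $dv_{\bar g}$ forward by a Borel section of the surjection $M\to N$. This gives $\theta'$, and then $q_j'\in\mathcal Q$ because $0\le h_j\le1$. The assigned set is convex, since (a) and (c) are linear and $\cA$ is concave in $\varphi$. The correspondence has closed graph, by Lemmas \ref{lem:bar} and \ref{lem:usc}.

The Kakutani--Fan--Glicksberg theorem \cite{Fan} states that a correspondence of a compact convex set in a locally convex space has a fixed point if it has closed graph and non-empty convex values. Let $(\mu,\varphi,\theta,q)$ be a fixed point.

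If $Z\subset\hM$ is a null set or the set $\{J=0\}$, then $u(Z)$ is null, so $\theta(Z)=0$ by (c). Thus $\theta$ has a density of the form $sJ$. The area formula gives, for almost every $x$,
$$q_j(x)=\sum_{y\in u^{-1}(x)}h_j(y)s(y).$$
Since $f_j\ge h_j^{1/p}$ and the power $1/p$ is subadditive, $\sum_{y\in u^{-1}(x)}f_js^{1/p}\ge q_j(x)^{1/p}$.

Now multiply \eqref{eq:jac} by $\theta^{1/p}$ and integrate over $M$. Unfolding the sums over $\Gamma$ and using the area formula again, we find
\begin{align*}
\sum_j\mu_j\int_{\hM}\theta^{\frac1p}|\nabla f_j|+\frac\varepsilon2
&\ge\sum_j\mu_j\,n\int_{\hM}f_j\,s^{\frac1p}\,\big((\det\nabla^2\varphi_j)^{\frac1n}\circ u\big)\,J\\
&\ge\sum_j\mu_j\,\cA(q_j,\varphi_j)\ \ge\ \sum_j\mu_j\,I\Big(\int_{\hM}h_j\theta\Big).
\end{align*}
In other words, $\sum\mu_jD_j(\theta)\le\varepsilon/2$. By (a) and \eqref{eq:moll},
$$\max_jD_j(S_\delta\theta)=\sum_j\mu_jD_j(S_\delta\theta)\le\varepsilon.$$
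So $S_\delta\theta$ is the required density.
\end{proof}

A weak limit of these conformal factors could in principle lose volume. The isoperimetric inequality itself prevents this.

\begin{proposition}\label{prop:limit}
There is a non-negative $w\in L^p(M)$ with $\int_Mw^p=V$ such that every test pair satisfies
$$\int_{\hM}w|\nabla f|\ge I\Big(\int_{\hM}hw^p\Big).$$
\end{proposition}

\begin{proof}
The densities in Proposition \ref{prop:finite} form a net, indexed by $\varepsilon$ and by the finite sets of test pairs. Along a subnet, $\theta\,dv_g$ converges to a measure $m$ of mass $V$, and $\theta^{1/p}$ converges weakly in $L^p$ to some $w\ge0$. Then $\int_Mw^p\le V$, and $\int w|\nabla f|\ge I(\int h\,dm)$ for every test pair. It suffices to prove $m\le w^pdv_g$, because the total masses then force equality.

Let $r$ be small and let $0<\delta\le1$. Cut-off functions between two concentric balls give
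\begin{equation}\label{eq:annulus}
n\omega_n^{\frac1n}\,m(B_r(y))^{\frac1p}\le\frac1{\delta r}\int_{B_{(1+\delta)r}(y)\setminus B_r(y)}w.
\end{equation}
For $\delta=1$, H\"older's inequality yields $m(B_r(y))\le K\int_{B_{2r}(y)}w^p$, with $K$ independent of $y$ and $r$. Integrate this against a non-negative continuous function of $y$, divide by $r^n$ and let $r\to0$. The result is $m\le2^nKw^pdv_g$, so $m$ has a density $m'$.

At a common Lebesgue point of $m'$ and $w$, inequality \eqref{eq:annulus} gives
$$(m')^{\frac1p}\le\frac{(1+\delta)^n-1}{n\delta}\,w.$$
Letting $\delta\to0$ completes the proof.
\end{proof}

The regularity of $w$ comes from small balls, where scalar curvature enters.

\begin{lemma}\label{lem:sub}
Let $w\in L^p(M)$ be non-negative. Suppose that for every $y\in M$ and almost every $r$ below the injectivity radius,
$$\int_{\partial B_r(y)}w\,d\sigma_g\ge I\Big(\int_{B_r(y)}w^p\Big).$$
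Then $w^{\frac{n+1}{n-1}}$ is integrable, and in the sense of distributions
\begin{equation}\label{eq:sub}
2\Delta_gw\ \ge\ R_g\,w+n(n-1)\,w^{\frac{n+1}{n-1}}.
\end{equation}
Moreover, $w$ has a bounded upper semicontinuous representative.
\end{lemma}

\begin{proof}
The volume and boundary area of $B_r(y)$ are
$$V_r=\omega_nr^n\Big(1-\frac{R_gr^2}{6(n+2)}+O(r^4)\Big),\qquad A_r=n\omega_nr^{n-1}\Big(1-\frac{R_gr^2}{6n}+O(r^4)\Big).$$
Let $w_r(y)$ and $w_r^\partial(y)$ be the means of $w$ over the ball and over its boundary. By Jensen's inequality, $\int_{B_r}w^p\ge V_rw_r^p$, and both sides tend to zero uniformly in $y$. The hypothesis and \eqref{eq:Iexp} therefore give, for almost every $r$ and almost every $y$,
\begin{equation}\label{eq:means}
w_r^\partial-w_r\ \ge\ \frac{r^2}{2n(n+2)}\Big[(R_g-o(1))\,w_r+\big(n(n-1)-o(1)\big)\,w_r^{\frac{n+1}{n-1}}\Big].
\end{equation}
The errors are uniform in $y$.

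Let $\psi\ge0$ be smooth. The quantities $V_r$ and $A_r$ vary by a factor $1+O(r^3)$ over distance $r$. Moving the means from $w$ to $\psi$, we get
$$\int_M\psi\,(w_r^\partial-w_r)=\Big(\frac{r^2}{2n}-\frac{r^2}{2(n+2)}\Big)\int_Mw\,\Delta_g\psi+O(r^3)=\frac{r^2}{n(n+2)}\int_Mw\,\Delta_g\psi+O(r^3).$$
Multiply \eqref{eq:means} by $\psi/r^2$, integrate and let $r\to0$. Fatou's lemma proves \eqref{eq:sub}, and the choice $\psi=1$ proves the integrability.

By \eqref{eq:sub}, we have $\Delta_gw\ge-Kw$ for some constant $K$. Hence the smooth functions $e^{Kt}S_tw$ are non-decreasing in $t$. Their infimum over $t>0$ is bounded and upper semicontinuous, and it equals $w$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $w$ from Proposition \ref{prop:limit}. Let $\Omega\subset\hM$ be relatively compact and open, with smooth boundary. We use cut-off functions of the distance to $\Omega$ and let $h$ increase to $\mathbf 1_\Omega$. For all small $s>0$, this gives
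\begin{equation}\label{eq:collar}
\frac1s\int_{\{0<d(\cdot,\Omega)<s\}}w\ \ge\ I\Big(\int_\Omega w^p\Big).
\end{equation}

For balls, \eqref{eq:collar} and Lebesgue differentiation in the radius verify the hypothesis of Lemma \ref{lem:sub}. So we may assume that $w$ is bounded and upper semicontinuous. By the reverse Fatou lemma, the upper limit of the left-hand side of \eqref{eq:collar} as $s\to0$ is then at most $\int_{\partial\Omega}w\,d\sigma_g$. Therefore $z=w^{1/(n-1)}$ is an isoperimetric factor, and $\int_Mz^n=\int_Mw^p=V$.
\end{proof}

\section{Volume comparison}

A lower bound on scalar curvature limits the volume of every isoperimetric factor:

\begin{proposition}\label{prop:upper}
If $R_g\ge-n(n-1)$ and $z$ is an isoperimetric factor for $g$, then $\int_Mz^n\le V_M(g)$. Equality implies that $z=1$ almost everywhere and $R_g=-n(n-1)$.
\end{proposition}

\begin{proof}
Integrating \eqref{eq:sub} with $w=z^{n-1}$ gives
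$$\int_M\big(R_g+n(n-1)\big)z^{n-1}+n(n-1)\int_M\big(z^{n+1}-z^{n-1}\big)\le0.$$
For $z\ge0$, we have $z^{n+1}-z^{n-1}\ge\frac2n(z^n-1)$, with equality only at $z=1$. Indeed, the derivative of the difference is $z^{n-2}(z-1)\big((n+1)z+n-1\big)$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary A]
Theorem A and Proposition \ref{prop:upper} give $V_N(\bar g)=\int_Mz^n\le V_M(g)$.

Suppose that equality holds. Then $z=1$ almost everywhere, $R_g=-n(n-1)$, and $g$ minimizes volume among metrics with this scalar curvature. We show by the usual argument that $g$ is Einstein.

Let $E$ be the trace-free Ricci tensor. The operator $-\Delta_g+n$ is invertible. So the implicit function theorem provides a path $g_s=e^{2\psi_s}(g+sE)$ with $g_0=g$ and $R_{g_s}=-n(n-1)$. Let $\dot g$ be its derivative at $s=0$. Minimality gives $\int_M\tr\dot g=0$. Integrating the linearized scalar curvature, we obtain
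$$0=-\int_M\langle Ric_g,\dot g\rangle=-\int_M|E|^2.$$
Thus $Ric_g=-(n-1)g$.

By \eqref{eq:iso}, the volumes of small balls satisfy $\frac d{dr}V_r\ge I(V_r)$, and hence $V_r\ge\mathsf V(r)$. The equality case of Bishop's inequality shows that $g$ has constant curvature $-1$.
\end{proof}

For the second corollary, we need one more property of the profile.

\begin{lemma}\label{lem:convex}
For every $v>0$, there is $b>0$ such that
$$I(vz^n)\ge I(v)\big(z^{n-1}+b\,(z^n-z^{n-1})\big)\qquad\text{for all }z\ge0.$$
\end{lemma}

\begin{proof}
This is the tangent line inequality for $\Lambda(s)=I(s^n)/s^{n-1}$ at $s=v^{1/n}$. So it suffices to show that $\Lambda'$ is positive and increasing. When $s^n=\mathsf V(r)$, we have $\Lambda'(s)=(n-1)U(r)$, where
$$U=n\coth r-\frac{\mathsf A}{\mathsf V},\qquad U'=n-(n+1)U\coth r+U^2.$$
Near zero, $U=\frac{nr}{n+2}+O(r^3)$ and $U'>0$. At a first zero of $U'$, we would have $U>0$ and $U''=(n+1)U/\sinh^2r>0$, which is impossible.
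\end{proof}

\begin{proof}[Proof of Corollary B]
Take $z$ from Theorem A. Since $I$ is concave and $I(0)=0$, every set $\Omega$ of $g$-volume at most $v$ satisfies
$$I\Big(\int_\Omega z^n\Big)\ge\frac1v\int_\Omega I(vz^n).$$
Apply this and \eqref{eq:iso} to the sets $\{f_j>s\}$, where $s>0$ is a regular value. The coarea formula gives
$$\int_{\hM}z^{n-1}|\nabla f_j|\ge\frac1v\int_{\hM}f_j\,I(vz^n).$$

Next, $z^n-z^{n-1}\ge\frac1n(z^n-1)$ and $\int_Mz^n\ge V_M(g)$. So $\int_M(z^n-z^{n-1})\ge0$. Summing over $j$ and using Lemma \ref{lem:convex}, we conclude that
$$\int_Mz^{n-1}\sum_{j,\gamma}|\nabla(f_j\circ\gamma)|\ \ge\ \frac1v\int_MI(vz^n)\ \ge\ \frac{I(v)}v\int_Mz^{n-1}.$$
Since $\int_Mz^{n-1}>0$, the corollary follows.
\end{proof}

\appendix

\section{Hessians of convex functions}

Let $\varphi$ be convex near $x_0\in\Hn$, and work in normal coordinates on the ball of radius $2r$ about $x_0$. The Christoffel symbols there are $O(r)$. So the geodesic and Euclidean midpoints of two points $x$ and $x'$ differ by $O(r|x-x'|^2)$. It follows that
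\begin{equation}\label{eq:semi}
\varphi^r(x)=\varphi(x)+Kr|x|^2
\end{equation}
is convex in the Euclidean sense, where $K$ depends only on $n$ and a Lipschitz bound for $\varphi$.

The standard properties of subdifferentials therefore carry over. These include the sum rule and the almost everywhere convergence of gradients under uniform convergence. By Alexandrov's theorem \cite[Theorems 14.1 and 14.25]{Villani}, almost every point $x_0$ is \emph{regular}. This means that for some symmetric form $\nabla^2\varphi(x_0)\ge0$, in normal coordinates at $x_0$,
\begin{equation}\label{eq:Alex}
\sup_{\xi\in\partial\varphi(x)}\big|\xi-\nabla\varphi(x_0)-\nabla^2\varphi(x_0)x\big|=o(|x|).
\end{equation}

The next lemma is a relative of the upper semicontinuity of affine surface area \cite{Lutwak}; compare also \cite{DST}.

\begin{lemma}\label{lem:usc}
Let $B\subset\Hn$ be a closed ball. Suppose that convex functions $\varphi_i$ converge uniformly to $\varphi$ on a larger ball, and that $q_i:B\to[0,1]$ converge weak-$*$ to $q$. Then
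$$\limsup_{i\to\infty}\cA(q_i,\varphi_i)\le\cA(q,\varphi)<\infty.$$
\end{lemma}

\begin{proof}
Put $D_i=\det\nabla^2\varphi_i$ and $D=\det\nabla^2\varphi$. The $\varphi_i$ are uniformly Lipschitz near $B$. If $K$ in \eqref{eq:semi} is large enough, the Euclidean Hessian of $\varphi_i^r$ dominates $\nabla^2\varphi_i$. Hence
$$\int_{B_r(x_0)}D_i\,dv\le(1+O(r))\,\big|\partial\varphi_i^r(B_r(x_0))\big|,$$
where the bars denote Lebesgue measure. The same bound holds for $\varphi$. In particular, $D$ is integrable on $B$, and we may assume that $D_i\,dv$ converges near $B$ to a measure $\nu$.

The upper semicontinuity of subdifferentials gives
$$\nu(B_r(x_0))\le(1+O(r))\,\big|\partial\varphi^r\big(\overline{B_r(x_0)}\big)\big|.$$
If $x_0$ is regular, the right-hand side is at most $(D(x_0)+o(1))\,\omega_nr^n$, by \eqref{eq:Alex}. So the absolutely continuous part of $\nu$ is at most $D\,dv$.

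For every $\zeta>0$, we have $nq_i^{1/p}D_i^{1/n}\le(n-1)\zeta^{-1}q_i+\zeta^{n-1}D_i$. Thus every positive continuous function $\zeta$ on $B$ satisfies
$$\limsup_{i\to\infty}\cA(q_i,\varphi_i)\le(n-1)\int_B\zeta^{-1}q\,dv+\int_B\zeta^{n-1}\,d\nu.$$
By approximation, this also holds for Borel functions $\zeta$ with values in $[\delta,\delta^{-1}]$.

Take $\zeta=\delta$ on $\{q=0\}$ and on a null set carrying the singular part of $\nu$. Elsewhere, let $\zeta$ be the point of $[\delta,\delta^{-1}]$ nearest to $(q/D)^{1/n}\in(0,\infty]$. The right-hand side is then at most $\cA(q,\varphi)+O(\delta)$. Letting $\delta\to0$ proves the lemma.
\end{proof}

\end{document}
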